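\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fs}{\mathfrak s}
\newcommand{\sn}{\mathsf n}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Krylov's law for a dilute gas with exponentially weak noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Lyapunov exponents of $N$ particles that interact through a smooth repulsive potential and are coupled to a Langevin heat bath with friction $\gamma$. For the Jacobi operator along a trajectory, we prove a Wegner estimate that is uniform in $N$ and holds at all spectral scales below $\gamma^2$. The proof combines a dilation of time with integration by parts on Wiener space, carried out one particle at a time.

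We then show that, at small density $\rho$ and in every dimension $d\geq2$, the sum of the positive exponents per particle equals $\frac{d-1}{2}\nu\log(1/\rho)+O(\rho)$, where $\nu$ is the collision frequency. This is the law predicted by kinetic theory. The error is uniform in $N\geq2$, and the friction may be as small as $\exp(-\rho^{-a})$. The dynamics includes focusing collisions and collisions of many particles, and no invariant cone field is assumed.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns a gas of $N\geq2$ particles on the torus $\R^d/L\mathbb Z^d$, $d\geq2$, governed by the Langevin equation
\begin{equation}\label{eq:sde}
 dq=p\,dt,\qquad dp=-\nabla U(q)\,dt-\gamma p\,dt+\sqrt{2\gamma}\,dW,\qquad U(q):=\sum_{i<j}\Phi(q_i-q_j).
\end{equation}
Here $W$ is a Brownian motion in $\R^n$, $n:=dN$, and $\Phi$ is a smooth repulsive potential of range one. Mass and temperature equal one, and $\gamma=0$ gives Newton's equations. Let $\lambda_1\geq\dots\geq\lambda_{2n}$ be the Lyapunov exponents in equilibrium, and put
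\[
 h:=\sum_k\max\{\lambda_k,0\}.
\]
This is the sum that appears in Pesin's entropy formula. We ask how large $h/N$ is when $N$ is arbitrary and $\gamma$ is extremely small.

At low density, a comparison of scales suggests the answer. Set
\[
 \rho:=\frac{N-1}{L^d},\qquad \nu:=\frac{2\pi^{(d-1)/2}}{\Gamma(d/2)}\,\rho .
\]
A particle collides with frequency $\nu$, so its free path is of order $1/\rho$. A collision turns a transversal displacement into a change of velocity, which the next flight magnifies by a factor of order $1/\rho$. There are $d-1$ transversal directions and $N\nu/2$ collisions per unit time. One therefore expects
\begin{equation}\label{eq:law}
 \frac hN\sim\frac{d-1}{2}\,\nu\log\frac1\rho,\qquad \rho\to0 .
\end{equation}
The logarithm goes back to N.~S.~Krylov \cite{Kr}, and we call \eqref{eq:law} Krylov's law. Van Beijeren, Dorfman, Posch and Dellago \cite{BDPD} derived it from kinetic theory, for $d=2,3$ and $\gamma=0$, as a prediction for gases with short-range repulsive forces in the thermodynamic limit. They confirmed it numerically for hard discs and spheres. Their calculation neglects multiple collisions and treats successive collisions as independent.

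We prove \eqref{eq:law} for smooth potentials, uniformly in $N$, under a noise that may be exponentially small in a power of $1/\rho$. Part~\ref{part:spec} establishes a spectral estimate which limits the growth that a rare event can cancel. Part~\ref{part:gas} computes the growth produced by binary collisions and uses this estimate to discard all other interactions.

\medskip

For hard balls, every collision preserves a cone field in the tangent space. This underlies the entropy formulas and bounds of Sinai and Chernov for finite and infinite systems; see the survey \cite{Ch}. Donnay--Liverani \cite{DL} and B\'alint--T\'oth \cite{BT} found invariant cones for one particle moving among suitable fixed soft scatterers. Smooth interactions can also create stable periodic orbits, already for two particles \cite{Do}. In a gas, three or more particles sometimes interact at once, and such an encounter may turn expanded directions into contracting ones. Its rarity does not settle the matter, because the growth it cancels may have accumulated over an arbitrarily long time.

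The same obstruction occurs for the standard map. There it was overcome only recently, by OpenAI \cite{OA} and, with explicit constants, by Slijep\v cevi\'c \cite{Sl}. Both works treat a map of the two-torus. Earlier, Blumenthal--Xue--Young \cite{BXY} showed that an exponentially small noise suffices to recover the expected exponent. Blumenthal--Xue--Yang \cite{BXYa} extended this to $N$ coupled standard maps. They fix $N$ before choosing the large parameter, and their noise is nondegenerate on the Grassmann bundle. They leave open both the limit $N\to\infty$, for which they mention gases as a motivation, and noise that acts on only half of the coordinates. Equation \eqref{eq:sde} presents both difficulties.

For weakly damped stochastic differential equations, Bedrossian--Blumenthal--Punshon-Smith \cite{BBP} obtained positive exponents from a Fisher information identity. Their argument is carried out in a fixed dimension and shows that the top exponent is much larger than the damping. We know of no earlier positive lower bound on $h/N$, uniform in $N$, for a gas with a smooth potential, with or without noise.

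\subsection{Main results}

We first specify the potentials.

\begin{assumption}\label{as}
The function $\Phi(x)=\phi(|x|)$ belongs to $C^3(\R^d)$, with $\phi=0$ on $[1,\infty)$, $\phi'<0$ on $(0,1)$ and $\phi''(0)<0$. There are $r_1\in(0,1)$ and $m,c>0$ such that, on $[r_1,1]$, the function $r\phi'(r)$ is nondecreasing and $|\phi'(r)|\geq c(1-r)^m$.
\end{assumption}

An example is $\Phi(x)=A(1-|x|^2)_+^k$ with $A>0$ and $k\geq4$. Since $A$ is arbitrary, so is the temperature. At high energy the deflection angle vanishes for both central and grazing collisions, so it is not monotone in the impact parameter.

The Gibbs measure, proportional to $e^{-U(q)-|p|^2/2}\,dq\,dp$, is invariant for \eqref{eq:sde}. It is ergodic: by Girsanov's theorem the transition probabilities are equivalent to those for $U=0$, which have positive densities. We always start from this measure. The linearized equation has bounded coefficients, so the multiplicative ergodic theorem provides deterministic exponents $\lambda_k$.

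If $\delta q$ solves the linearized equation, then $\psi:=e^{\gamma t/2}\delta q$ satisfies
\begin{equation}\label{eq:jac}
 \ddot\psi=V(t)\psi,\qquad V(t):=\tfrac14\gamma^2-\nabla^2U(q(t)).
\end{equation}
The \emph{Jacobi operator} is $H_T:=-\partial_t^2+V$ on $L^2((0,T);\R^n)$ with Dirichlet conditions. Let $\cN_T(\eta)$ be the number of its eigenvalues in $[-\eta,\eta]$.

\begin{theorem}\label{thm:wegner}
Under Assumption~\ref{as}, there are $\rho_0,C>0$ and $\alpha\in(0,1)$, depending only on $d$ and $\Phi$, such that
\[
 \limsup_{T\to\infty}\frac{\E\,\cN_T(\eta)}{NT}\leq C\eta^\alpha
\]
whenever $N\geq2$, $\rho\leq\rho_0$, $0<\gamma\leq1/2$ and $0<\eta\leq\gamma^2$.
\end{theorem}

The second theorem is the main result of the paper.

\begin{theorem}\label{thm:main}
Under Assumption~\ref{as}, there are $a,\rho_0,C>0$, depending only on $d$ and $\Phi$, with the following property. If $N\geq2$, $\rho\leq\rho_0$ and
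\[
 \exp(-\rho^{-a})\leq\gamma\leq\rho^7,
\]
then
\[
 \Big|\frac hN-\frac{d-1}{2}\,\nu\log\frac1\rho\Big|\leq C\rho .
\]
In particular, $\lambda_1\geq h/(dN)\geq C^{-1}\rho\log(1/\rho)$.
\end{theorem}

\begin{remark}
No relation between $N$ and $(\rho,\gamma)$ is required. The theorem therefore covers the thermodynamic limit at fixed $\rho$ and $\gamma$, as well as the Boltzmann--Grad scaling $L\asymp1/\rho$. The upper bound on $\gamma$ only keeps individual collisions close to deterministic ones and has not been optimized. The lower bound is essential to our argument, and the case $\gamma=0$ is not settled here.
\end{remark}

\subsection{Main ideas and proof strategy}

In Part~\ref{part:spec}, we measure volume growth by the determinant of $H_T$, as in the Thouless formula \cite{CS,KS}; see Knill \cite{Kn} for this point of view on the standard map. A cancellation then corresponds to an eigenvalue very close to zero, so an estimate of Wegner type \cite{We} is needed. The potential $V$ is not monotone in the noise. However, a dilation of time changes an eigenvalue by a multiple of the kinetic energy of its eigenfunction, and this has a sign. Differentiation along a vector field is a familiar substitute for monotonicity in random Schr\"odinger operators \cite{Kl,HK}. Here the vector field is the path variation $t\,p(t)$. After smoothing, it is induced by an adapted shift of $W$, so Bismut's integration by parts \cite{Bi} applies. We perform it for each particle separately and subtract the operator in which that particle does not interact. A spectral shift bound, used as in \cite{CHN}, makes each term independent of $N$.

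In Part~\ref{part:gas}, we divide time into slabs that are much longer than a collision and much shorter than a free flight. Most collisions are isolated in their slab and have nondegenerate scattering. The boundary form of such a collision is nonnegative even when it focuses; this is a version of the defocusing mechanism behind the cone constructions in \cite{Wo,DL,BT}. Their contribution to the determinant is then bounded below by a Gaussian integral. The remaining interactions form a fraction $O(\rho^a)$ of the total. By Theorem~\ref{thm:wegner}, each costs $O(\log(1/\gamma))$ on average, which explains the range of $\gamma$ in Theorem~\ref{thm:main}.

\smallskip
\paragraph{\em Organization of the paper.} Section~\ref{sec:op} collects basic facts about the Jacobi operator, and Section~\ref{sec:weg} proves Theorem~\ref{thm:wegner}. Section~\ref{sec:coll} analyzes and counts binary collisions. Section~\ref{sec:vol} proves Theorem~\ref{thm:main}. The nondegeneracy of two-body scattering is verified in Appendix~\ref{app}.

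Throughout, $\rho$ is sufficiently small and $\gamma\leq1/2$. The constants $C,c>0$, including those in exponents, depend only on $d$ and $\Phi$ unless a subscript indicates otherwise. We write $\|\cdot\|_1$ for the trace norm.

\part{Spectral estimates}\label{part:spec}

\section{The Jacobi operator}\label{sec:op}

We need two kinds of preliminary facts: bounds on the number of interactions in equilibrium, and the relation between eigenvalues, determinants and Lyapunov exponents.

\subsection{Equilibrium bounds}

Two particles are \emph{in contact} when their distance is less than one. Let $Z_k$ be the integral of $e^{-U}$ for $k$ particles on the same torus, and let $\omega_d$ be the volume of the unit ball. Since $\Phi\geq0$ has range one,
\begin{equation}\label{eq:Z}
 (1-\omega_d\rho)L^dZ_{k-1}\leq Z_k\leq L^dZ_{k-1},\qquad 1\leq k\leq N .
\end{equation}
Hence the joint density of $k$ positions is at most $Z_{N-k}/Z_N\leq(2L^{-d})^k$. The momenta are standard Gaussians, independent of the positions. In particular,
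\begin{equation}\label{eq:V1}
 \E\|V(t)\|_1\leq CN(\rho+\gamma^2).
\end{equation}
If $i$ and $j$ are in contact at some time of an interval $I$ with $|I|\geq1$, then
\begin{equation}\label{eq:count}
 1\leq\int_I\mathbf 1_{\{|q_i-q_j|\leq2\}}\,(1+|p_i-p_j|)\,dt .
\end{equation}
Indeed, either their distance stays below $2$ throughout $I$, or it crosses $[1,2]$. Given $I$, write $i\sim j$ if such a contact occurs or $i=j$, and put
\[
 \deg_j:=\#\{i:i\sim j\},\qquad \Xi_j:=\sum_{i\sim j}\deg_i^2 .
\]

\begin{lemma}\label{lem:deg}
For $I=[0,T]$, $T\geq1$, and every integer $r\geq1$, we have $\E\deg_j^r\leq C_rT^r$ and $\E\,\Xi_j^r\leq C_rT^{3r+1}$.
\end{lemma}
\begin{proof}
At a fixed time, the sum over $i\neq j$ of the integrand in \eqref{eq:count} has all moments bounded, by the density bound above. Stationarity and Minkowski's inequality give the first estimate. Next,
\[
 \Xi_j^r\leq\deg_j^{r-1}\sum_{i\sim j}\deg_i^{2r}\leq\sum_{i\sim j}(\deg_j^{3r}+\deg_i^{3r}).
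\]
By exchangeability, the last sum has expectation $2\E\deg_j^{3r+1}$.
\end{proof}

\subsection{Eigenvalues and determinants}

Let $E_k$ be the eigenvalues of $H_T$, and put $\sn_T(E):=\#\{k:E_k\leq E\}$. By the min--max principle, such a counting function changes by at most $l$ if we impose $l$ linear conditions on the form domain or add an operator of rank $l$. Moreover,
\begin{equation}\label{eq:form}
 |\langle V\psi,\psi\rangle|\leq C\sum_i\deg_i|\psi_i|^2 .
\end{equation}
On an interval of length between $1$ and $2$, there are thus at most $C\sum_i(\deg_i+E_+)^{1/2}$ Dirichlet eigenvalues below $E$. Cutting $[0,T]$ into such intervals gives
\begin{equation}\label{eq:weyl}
 \E\,\sn_T(E)\leq CNT\sqrt{1+E_+},\qquad T\geq1 .
\end{equation}

For $z\in\mathbb C$, let $J_T(z)$ be the transfer matrix of $\ddot\psi=(V-z)\psi$ on $[0,T]$, acting on $(\psi,\dot\psi)$. By subadditivity,
\[
 \widehat h(z):=\lim_{T\to\infty}\frac1T\E\log\|\wedge^nJ_T(z)\|=\inf_{T>0}\frac1T\E\log\|\wedge^nJ_T(z)\| .
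\]
As an infimum of continuous functions, $\widehat h$ is upper semicontinuous. The cocycle $J_T(0)$ is symplectic, so its exponents $\lambda_k+\gamma/2$ are symmetric about zero. Therefore
\begin{equation}\label{eq:hhat}
 0\leq\widehat h(0)-h\leq n\gamma/2 .
\end{equation}

Let $Q$ be the matrix solution of $\ddot Q=(V-z)Q$ with $Q(0)=0$ and $\dot Q(0)=I$. The determinant $D_T(z):=\det Q(T)$ is an $n\times n$ minor of $J_T(z)$, so $|D_T(z)|\leq\|\wedge^nJ_T(z)\|$. It is entire of order at most $1/2$, and its zeros are the $E_k$, with multiplicity. Hadamard's factorization theorem gives
\begin{equation}\label{eq:had}
 \log\frac{|D_T(\ii\eta)|}{|D_T(\ii\eta')|}=\frac12\sum_k\log\frac{E_k^2+\eta^2}{E_k^2+\eta'^2},\qquad \eta,\eta'>0 .
\end{equation}
In particular, $|D_T(\ii\eta)|\geq|D_T(0)|$. These facts about $D_T$, and the next lemma, hold for every bounded real symmetric potential.

\begin{lemma}\label{lem:i}
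For $T\geq1$,
\[
 -C_*-\sqrt2\int_0^T\|V\|_1\,dt\leq\log|D_T(\ii)|-\frac{nT}{\sqrt2}\leq n+\sqrt2\int_0^T\|V\|_1\,dt,
\]
where $C_*$ depends only on $n$ and on a bound for $\sup_t\|V(t)\|$.
\end{lemma}
\begin{proof}
Take $z=\ii$ and $k_0:=e^{-\ii\pi/4}$, so that $k_0^2=-z$. A solution with $\psi(0)=0$ satisfies
\begin{equation}\label{eq:im}
 \operatorname{Im}\big(\overline{\psi(t)}\cdot\dot\psi(t)\big)=-\int_0^t|\psi|^2\,ds .
\end{equation}
Thus $Q(t)$ is invertible for $t>0$, and $Z:=\dot QQ^{-1}$ has $\operatorname{Im}Z\leq0$. It follows that $\|(Z+k_0)^{-1}\|\leq\sqrt2$. The matrix $\Delta:=\dot Q+k_0Q$ satisfies $\Delta(0)=I$ and $\dot\Delta=k_0\Delta+VQ$, whence
\[
 \frac{d}{dt}\log\det\Delta=nk_0+\tr\big(V(Z+k_0)^{-1}\big).
\]
Since $Q=(Z+k_0)^{-1}\Delta$, the upper bound follows. For the lower bound, it suffices to bound $\|Z(T)\|$. The equation gives $\int_{T-1}^T|\psi|^2\geq c_*|\dot\psi(T)|^2$, and \eqref{eq:im} then yields $|\psi(T)|\geq c_*|\dot\psi(T)|$.
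\end{proof}

\section{The Wegner estimate}\label{sec:weg}

Fix $T\geq1$ and $0<\eta\leq1/4$. Choose a smooth nonincreasing function $f$, equal to $1$ on $(-\infty,-2\eta]$ and to $0$ on $[2\eta,\infty)$, with $|f'|\leq C/\eta$ everywhere and $|f'|\geq1/(4\eta)$ on $[-\eta,\eta]$. We regard
\[
 F_T:=\tr f(H_T)
\]
as a function of the path $q\in C([0,T];\R^n)$. For fixed $N,T,\eta$, it is $C^1$ with bounded derivative. Write $F_T'[g]$ for its derivative in the direction $g$. Let $F_T^{(j)}$ be the same functional after all terms involving particle $j$ have been deleted from $U$. It does not depend on $q_j$.

\subsection{Local trace bounds}

Let $\chi_i$ be the projection onto the coordinates of particle $i$, and let $\Pi_l$ be the projection onto the first $l$ sine modes in time.

\begin{lemma}\label{lem:loc}
Let $A$ be a bounded self-adjoint operator on $L^2((0,T);\R^n)$. If $(\psi_k)$ are orthonormal Dirichlet eigenfunctions of $H=-\partial_t^2+A$ with eigenvalues in $[-1,1]$, then
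\[
 \sum_k|\chi_i\psi_k(t)|^2\leq CT^3(1+\|\chi_iA\|)^2,\qquad
 \sum_k\|(1-\Pi_l)\chi_i\psi_k\|^2\leq\frac{CT^4}{l^3}(1+\|\chi_iA\|)^2 .
\]
\end{lemma}
\begin{proof}
Let $P$ project onto their span, and put $G:=(-\partial_t^2)^{-1}$. Then $\chi_iP=G\chi_i(H-A)P$ and $\|\chi_i(H-A)P\|\leq1+\|\chi_iA\|$. The kernel of $G$ is bounded by $T$, and its eigenvalues are $(T/\pi j)^2$, $j\geq1$. Bessel's inequality gives the first bound, and the Hilbert--Schmidt norm of $(1-\Pi_l)G\chi_i$ gives the second.
\end{proof}

\begin{lemma}\label{lem:ssf}
For every continuous $g$ and every $j$,
\[
 |F_T'[g]|\leq\frac{CT^3}{\eta}\sum_j\Xi_j^2\int_0^T|g_j|\,dt,\qquad
 |F_T-F_T^{(j)}|\leq CT^4\eta^{-1/4}\,\Xi_j^2 .
\]
\end{lemma}
\begin{proof}
The variation $g$ changes $V$ by $\delta V=-\nabla^3U(q)[g]$. Pointwise in time,
\[
 |\langle\delta V\psi,\psi\rangle|\leq C\sum_j|g_j|\sum_{i\sim j}(|\psi_i|^2+|\psi_j|^2).
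\]
Since $F_T'[g]=\sum_kf'(E_k)\langle\delta V\psi_k,\psi_k\rangle$ and $\|\chi_iV\|\leq C\deg_i$, the first bound follows from Lemma~\ref{lem:loc}.

Let $Y$ be the part of $V$ coming from the pairs that contain $j$. It acts only on the particles $i\sim j$, and $\|Y\|\leq C\deg_j$. Put $Y_l:=(1-\Pi_l)Y(1-\Pi_l)$. The rank of $Y-Y_l$ is at most $2dl\deg_j$, and $f$ has total variation one. Hence
\[
 |\tr f(H_T-Y_l)-F_T^{(j)}|\leq2dl\deg_j .
\]
For $0\leq s\leq1$, Lemma~\ref{lem:loc} with $A=V-sY_l$ gives
\[
 \Big|\frac{d}{ds}\tr f(H_T-sY_l)\Big|\leq\frac{CT^4}{\eta l^3}\deg_j\sum_{i\sim j}(\deg_i+\deg_j)^2\leq\frac{CT^4}{\eta l^3}\,\Xi_j^2 .
\]
Take $l=\lceil\eta^{-1/4}\rceil$.
\end{proof}

\subsection{Dilation of time}

We will use the duality formula on Wiener space \cite[Section~1.3]{Nu}. If $\mathcal F$ is a $C^1$ functional of $W$ with bounded derivative and $u$ is adapted with $\E\int_0^T|u|^2<\infty$, then the derivative of $\mathcal F$ in the direction $\int_0^\cdot u$ has expectation $\E[\mathcal F\int_0^Tu\cdot dW]$. We apply it conditionally on the initial state.

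\begin{lemma}\label{lem:ibp}
If $\eta\leq\gamma^2$, then $\big|\E F_T'[t\,p]\big|\leq CNT^C\eta^{-9/10}$.
\end{lemma}
\begin{proof}
Fix a probability density $\zeta\in C_c^\infty(0,1)$. For $0<\eps<1$, set
\[
 \bar p(t):=\eps^{-1}\int_0^t\zeta\big((t-s)/\eps\big)\,p(s)\,ds .
\]
This process is smooth and adapted, and $\bar p(0)=0$. For $k\leq2$, the $k$th derivative of $\bar p_j$ has $L^4$ norm at most $C\eps^{-k}$. By \eqref{eq:sde}, $\|p_j(t)-p_j(s)\|_{L^2}\leq C|t-s|^{1/2}$ when $|t-s|\leq1$. Treating $t\leq\eps$ separately, we get $\|t(p_j-\bar p_j)(t)\|_{L^2}\leq CT\sqrt\eps$. Lemmas~\ref{lem:deg} and~\ref{lem:ssf} therefore imply
\begin{equation}\label{eq:smooth}
 \E\big|F_T'[t(p-\bar p)]\big|\leq CNT^C\eta^{-1}\sqrt\eps .
\end{equation}

For each $j$, put
\[
 g^j(t):=t\,\chi_j\bar p(t),\qquad u^j:=(2\gamma)^{-1/2}\big(\ddot g^j+\gamma\dot g^j+\nabla^2U(q)g^j\big).
\]
Since $|\nabla^2U(q)g^j|\leq C\deg_j|g^j|$, we have $\E\int_0^T|u^j|^2\leq CT^C\gamma^{-1}\eps^{-4}$. The position path is a $C^1$ function of $W$ with bounded derivative. As $g^j(0)=\dot g^j(0)=0$, uniqueness for the linearized equation shows that its derivative in the direction $\int_0^\cdot u^j$ is exactly $g^j$. This variation leaves $F_T^{(j)}$ unchanged. The duality formula thus gives
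\[
 \E F_T'[g^j]=\E\Big[(F_T-F_T^{(j)})\int_0^Tu^j\cdot dW\Big].
\]
By Cauchy--Schwarz and Lemmas~\ref{lem:deg} and~\ref{lem:ssf}, the modulus of this expression is at most
\[
 CT^C\eta^{-1/4}\gamma^{-1/2}\eps^{-2}\leq CT^C\eta^{-1/2}\eps^{-2}.
\]
Sum over $j$, add \eqref{eq:smooth}, and choose $\eps=\eta^{1/5}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wegner}]
The operator $H_T$ is unitarily equivalent to $-T^{-2}\partial_s^2+V(Ts)$ on $(0,1)$, and $\dot V=-\nabla^3U(q)[p]$. Differentiating the trace with respect to $T$, we obtain
\[
 T\partial_TF_T=2\sum_k|f'(E_k)|\,\|\dot\psi_k\|^2+F_T'[t\,p],
\]
where $\psi_k$ are the normalized eigenfunctions of $H_T$. Since $\|\dot\psi_k\|^2\geq\pi^2/T^2$, it follows that
\[
 \cN_T(\eta)\leq\eta T^2\big(T\partial_TF_T-F_T'[t\,p]\big).
\]
Let $T_1\geq1$. As $F_T\geq0$, we have $\int_{T_1}^{2T_1}T\partial_TF_T\,dT\leq2T_1F_{2T_1}$, and the mean of the right-hand side is at most $CNT_1^2$ by \eqref{eq:weyl}. Divide the previous inequality by $T^2$, integrate over $[T_1,2T_1]$ and use Lemma~\ref{lem:ibp}. We find a deterministic $T_0\in[T_1,2T_1]$ with
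\[
 \E\,\cN_{T_0}(\eta)\leq CNT_1^{C_0}\eta^{1/10},\qquad C_0=C_0(d,\Phi).
\]
Now cut a long interval into pieces of length $T_0$ and one remaining piece of length between $T_0$ and $2T_0$. Each cut imposes $n$ conditions. By stationarity and \eqref{eq:weyl},
\[
 \limsup_{T\to\infty}\frac{\E\,\cN_T(\eta)}{NT}\leq C\big(T_1^{-1}+T_1^{C_0}\eta^{1/10}\big).
\]
Take $T_1=\eta^{-\alpha}$ with $\alpha:=1/(10C_0+10)$.
\end{proof}

\subsection{Passing to complex energy}

The following consequence is the form in which Theorem~\ref{thm:wegner} enters Part~\ref{part:gas}.

\begin{proposition}\label{prop:reg}
With $\eta_*:=\gamma^{2+1/\alpha}$,
\[
 \widehat h(0)\geq\limsup_{T\to\infty}\frac1T\E\log|D_T(\ii\eta_*)|-CN\gamma .
\]
\end{proposition}
\begin{proof}
For $0<\eta'<\eta_*$, formula \eqref{eq:had} gives
\[
 \log\frac{|D_T(\ii\eta_*)|}{|D_T(\ii\eta')|}=\int_{\eta'}^{\eta_*}\sum_k\frac{s}{E_k^2+s^2}\,ds\leq4\int_{\eta'}^{\eta_*}\sum_{l\geq0}4^{-l}\cN_T(2^ls)\,\frac{ds}{s}.
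\]
By Theorem~\ref{thm:wegner} for $s\leq\gamma^2$, and by \eqref{eq:weyl} for larger $s$,
\[
 \limsup_{T\to\infty}\frac{\E\,\cN_T(s)}{NT}\leq C\big((s/\gamma^2)^\alpha+s/\gamma^2\big).
\]
The bound \eqref{eq:weyl} also justifies the reverse Fatou lemma in the sum and the integral. Hence
\[
 \limsup_{T\to\infty}\frac1T\E\log|D_T(\ii\eta_*)|\leq\widehat h(\ii\eta')+CN(\eta_*/\gamma^2)^\alpha=\widehat h(\ii\eta')+CN\gamma .
\]
Let $\eta'\downarrow0$ and use upper semicontinuity.
\end{proof}

\part{The dilute gas}\label{part:gas}

From now on $\gamma\leq\rho^7$. We fix
\begin{equation}\label{eq:par}
 R:=\lfloor\rho^{-1/(20d)}\rfloor,\qquad K:=\lceil1/\rho\rceil,\qquad \tau:=KR,\qquad \delta:=\sqrt\gamma\,R^{16}\leq\rho^{3.1}.
\end{equation}
The intervals $[(k-1)R,kR]$ are called \emph{slabs}, and the intervals $[(k-1)\tau,k\tau]$ are called \emph{windows}. Note that $R^2\ll\rho^{-1/d}\leq L$.

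\section{Binary collisions}\label{sec:coll}

We first describe one deterministic collision. We then show that nearly all contacts in the gas are small perturbations of such collisions.

\subsection{The scattering matrix}

For two isolated particles without noise, the relative position and its variations satisfy
\begin{equation}\label{eq:two}
 \ddot x=-2\nabla\Phi(x),\qquad \ddot\psi=-2\nabla^2\Phi(x(t))\psi .
\end{equation}
A \emph{collision orbit} is a solution $x$ that enters the open unit ball and has angular momentum $\Lambda:=|x\wedge\dot x|>0$. It is determined by its incoming velocity $v$, its impact vector $b\perp v$ with $|b|<1$, and the time $t_0$ at which $|x|$ attains its minimum $r$. The force is repulsive, so the polar angle turns by less than $\pi$. Inside the ball it turns at rate at least $\Lambda$. The orbit therefore spends at most time $\pi/\Lambda$ there.

Let $M$ be the centered Gaussian density on $\R^d$ with covariance $2I$. By Liouville's theorem and conservation of energy, on the initial states of collision orbits,
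\begin{equation}\label{eq:liou}
 e^{-\Phi(x)}M(\dot x)\,dx\,d\dot x=dt_0\,d\fm,\qquad d\fm:=|v|M(v)\,dv\,db .
\end{equation}
The total mass of $\fm$ is $\nu/\rho$.

Before and after the collision, a solution of the second equation in \eqref{eq:two} has the form $y^\mp+(t-t_0)w^\mp$. Define the scattering matrix by
\[
 \binom{y^+}{w^+}=\mathsf M\binom{y^-}{w^-},\qquad \mathsf M=\begin{pmatrix}\mathsf A&\mathsf B\\ \mathsf C&\mathsf D\end{pmatrix}.
\]
Let $e^-$ and $e^+$ be the incoming and outgoing directions, let $P^-$ project onto $(e^-)^\perp$, and put $O:=e^+(e^-)^\top$. The function $\dot x$ solves the linearized equation, and its Wronskian with any other solution is constant. Thus
\begin{equation}\label{eq:symm}
 \mathsf Ae^-=e^+,\qquad \mathsf Ce^-=0,\qquad e^+\cdot w^+=e^-\cdot w^- .
\end{equation}
In particular, $(e^+)^\top\mathsf C=0$ and $(e^+)^\top\mathsf D=(e^-)^\top$. Let $\mathsf C^\perp:(e^-)^\perp\to(e^+)^\perp$ be the restriction of $\mathsf C$. Define $\kappa\in[2,\infty]$ as the maximum of
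\[
 2,\qquad \Lambda^{-1},\qquad |v|,\qquad (1-r)^{-1},\qquad \|\mathsf M\|,\qquad \|(\mathsf C^\perp)^{-1}\|,
\]
and the norms of the transfer matrices of \eqref{eq:two} between any two times spent in the ball. The next lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:tail}
There is $\beta\in(0,1)$ such that $\fm(\kappa>s)\leq Cs^{-\beta}$ for all $s\geq1$.
\end{lemma}

We call a collision orbit \emph{admissible} if
\[
 \kappa\leq R^{1/10},\qquad t_*:=\min\{t_0,R-t_0\}\geq\sqrt R .
\]
Since $|v|\geq\Lambda\geq1/\kappa$, such an orbit satisfies $|x(t)|\geq2$ for $t\notin(0,R)$. On $[0,R]$, we have $|x|\leq R^2$, and all transfer matrices have norm at most $R^3$.

Consider any equation $\ddot\psi=V\psi$ on $[0,R]$ with $V$ symmetric. Let $J=(J^{kl})_{k,l=1,2}$ be its transfer matrix, and put $B:=J^{12}$. If $B$ is invertible, there is a unique solution with $\psi(0)=X$ and $\psi(R)=Y$. Its \emph{boundary form} is
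\begin{equation}\label{eq:S}
 S[X,Y]:=\psi\cdot\dot\psi\,\big|_0^R=X\cdot B^{-1}J^{11}X-2X\cdot B^{-1}Y+Y\cdot J^{22}B^{-1}Y .
\end{equation}
For free motion, $B=RI$ and $S=|Y-X|^2/R$.

\begin{lemma}\label{lem:block}
For the linearized equation along an admissible orbit, $\|B^{-1}\|\leq1$ and
\[
 S[X,Y]\geq\frac{c_0}{R}\big(|Y-OX|^2+|P^-X|^2\big),\qquad |\det B|\geq c_0R^d\,(t_*/\kappa)^{d-1},
\]
where $c_0\in(0,1)$ depends only on $d$.
\end{lemma}
\begin{proof}
Put $t_-:=t_0$, $t_+:=R-t_0$ and $|w|:=|w^+|+|w^-|$. Any solution has boundary values $X=y^--t_-w^-$ and $Y=y^++t_+w^+$. From $\mathsf Cy^-=w^+-\mathsf Dw^-$ and \eqref{eq:symm}, we obtain
\begin{equation}\label{eq:y}
 |P^-y^-|\leq2\kappa^2|w|,\qquad |y^+-Oy^-|=|\mathsf AP^-y^-+\mathsf Bw^-|\leq3\kappa^3|w| .
\end{equation}
The last identity in \eqref{eq:symm} gives
\[
 \psi\cdot\dot\psi\,\big|_0^R=t_+|w^+|^2+t_-|w^-|^2+(y^+-Oy^-)\cdot w^+-P^-y^-\cdot w^- .
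\]
Since $\kappa^3\ll t_\pm$, this is at least $\frac12(t_+|w^+|^2+t_-|w^-|^2)$. When $X=0$, the left-hand side equals $Y\cdot w^+$ and $Y=Bw^-$, so $\|B^{-1}\|\leq1$. By \eqref{eq:y}, both $|P^-X|$ and $|Y-OX|$ are at most $C(t_+|w^+|+t_-|w^-|)$. This proves the bound on $S$.

Next, $B=t_+t_-\mathsf C+t_-\mathsf A+t_+\mathsf D+\mathsf B$. As a map from $(e^-)^\perp\oplus\R e^-$ to $(e^+)^\perp\oplus\R e^+$, it has the form
\[
 \begin{pmatrix}t_+t_-\mathsf C^\perp+O(\kappa R)&O(\kappa t_+)\\ O(\kappa t_-)&R+O(\kappa)\end{pmatrix}
\]
by \eqref{eq:symm}. We have $t_+t_-\geq t_*R/2$ and $\kappa^2\ll t_*$. All singular values of the upper left block are therefore at least $t_+t_-/(2\kappa)$, and its Schur complement is $R+O(\kappa^3)$. The bound on $\det B$ follows.
\end{proof}

\subsection{Good pairs}

A pair $\{i,j\}$ is \emph{good} in the slab $[0,R]$ if the following conditions hold:
\begin{enumerate}[(G1)]
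\item its relative position and velocity at time $0$ are those of an admissible orbit $x^\circ$;
\item $\sup_{t\leq R}|W_i(t)-W_j(t)|\leq R$;
\item neither particle is in contact with a third one during the slab.
\end{enumerate}
The orbit $x^\circ$ is unique because $R^2\ll L$. For other slabs, we shift the definition in time and use the increments of $W$. Good pairs in one slab are disjoint.

We introduce two modifications of $V$. The potential $V^*$ retains $\gamma^2/4$ and, on each slab, only the terms of the good pairs. The potential $V^\circ$ consists of these pair terms alone, evaluated along the orbits $x^\circ$. Use the orthogonal coordinates $(\psi_i\pm\psi_j)/\sqrt2$ for each good pair. Both equations then split on a slab into blocks of dimension $d$: one \emph{collision block} for each good pair, and \emph{free blocks}. We mark the quantities in \eqref{eq:S} by $*$ or $\circ$ accordingly.

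\begin{lemma}\label{lem:stab}
Under {\rm(G1)} and {\rm(G2)}, the relative position and velocity of an isolated pair stay within $\delta$ of $(x^\circ,\dot x^\circ)$ on $[0,R]$. For every block, $B^*$ is invertible and
\[
 \|J^*-J^\circ\|\leq\delta,\qquad \|S^*-S^\circ\|\leq\delta,\qquad |\det B^*|\geq(1-\delta)^d|\det B^\circ| .
\]
\end{lemma}
\begin{proof}
Put $y:=(x-x^\circ,\ \dot x-\dot x^\circ-\sqrt{2\gamma}(W_i-W_j))$. While $|y|\leq1$, it solves the linearized equation along $x^\circ$ with a forcing of size $O(|y|^2+\sqrt\gamma R)$. Duhamel's formula and a continuity argument give $|y|\leq C\sqrt\gamma R^5$. Hence $\|V^*-V^\circ\|\leq C\sqrt\gamma R^5$ on every block. A second use of Duhamel's formula gives $\|J^*-J^\circ\|\leq C\sqrt\gamma R^{12}$. The other assertions follow from \eqref{eq:S}, $\|(B^\circ)^{-1}\|\leq1$ and $\|J^\circ\|\leq R^3$.
\end{proof}

\subsection{Counting collisions}

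Let $\cG$ be the set of good pairs in $[0,R]$. Divide this slab into $R$ unit intervals. Let $\cB$ be the number of couples $(\{i,j\},I)$ such that $\{i,j\}\notin\cG$ is in contact at some time of the unit interval $I$. Put $\beta_1:=\beta/20$.

\begin{proposition}\label{prop:count}
The following estimates hold.
\begin{enumerate}[(i)]
\item $\E|\cG|=\frac12N\nu R\,(1+O(R^{-\beta_1}))$.
\item $\E\sum_{\cG}\big(1+\log\kappa+\log(R/t_*)\big)\leq CN\rho R$.
\item $\E\,\cB\leq CN\rho R^{1-\beta_1}$.
\item For $R\leq t\leq1/\rho$, the expected number of pairs in $\cG$ one of whose members has a contact during $[R,R+t]$ is at most $CN\rho R\cdot\rho t$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Isolating a pair.} Let particles $1,2$ and the other $N-2$ particles evolve as two separate systems, with the given initial data and noise. This evolution agrees with \eqref{eq:sde} until the first contact between the systems. On configurations without such a contact, the Gibbs density of the positions equals
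\[
 c_NL^{-2d}e^{-\Phi(q_1-q_2)}\cdot Z_{N-2}^{-1}e^{-U(q_3,\dots,q_N)},\qquad c_N:=L^{2d}Z_{N-2}/Z_N .
\]
Everywhere else it is bounded by this expression, and $1\leq c_N\leq1+C\rho$ by \eqref{eq:Z}.

Let $\mathbb Q$ be the measure on relative initial states and relative noises of the isolated pair, with initial weight $e^{-\Phi}M\,dx\,d\dot x$. Since $\binom N2L^{-d}=N\rho/2$, every nonnegative function $G$ of these data satisfies
\begin{equation}\label{eq:iso}
 \E\sum_{i<j}G\,\mathbf 1_{\{i,j\text{ meet no third particle in }[0,t]\}}=\frac{N\rho}{2}\,c_N\int G\,(1-\varpi_t)\,d\mathbb Q .
\end{equation}
Here $\varpi_t$ is the conditional probability of a contact between the two systems by time $t$, when they are independent and the second is in equilibrium. Each particle of the second system is uniformly distributed, with Gaussian momentum. The total momentum of the pair is a stationary Gaussian process independent of its relative motion. Thus \eqref{eq:count} gives
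\begin{equation}\label{eq:varpi}
 \varpi_t\leq C\rho\int_0^t(1+|\dot x(s)|)\,ds,\qquad t\geq1 .
\end{equation}

\emph{Proof of {\rm(i)} and {\rm(ii)}.} Condition (G2) fails with probability at most $Ce^{-cR}$. Under (G1) and (G2), Lemma~\ref{lem:stab} and \eqref{eq:varpi} give $\varpi_R\leq C\rho R^2\leq C/R$. By \eqref{eq:liou} and \eqref{eq:iso}, the mean measure of the orbits of good pairs is therefore
\begin{equation}\label{eq:mean}
 \tfrac12N\rho\,(1+O(1/R))\,dt_0\,d\fm
\end{equation}
on the set of admissible orbits. Both assertions now follow from Lemma~\ref{lem:tail}.

\emph{Proof of {\rm(iii)}.} A \emph{contact period} of a pair is a connected component of its set of contact times in $[0,R]$. A period of length $l$ meets at most $l+2$ unit intervals. It thus suffices to bound the number and the total length of the periods of pairs outside $\cG$. In each case we subtract the contribution of $\cG$ from the total.

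The expected number of pairs in contact at time $0$ is at most $CN\rho$. Any other period begins with $|x|=1$. For all small $\eps$, it contributes at least $1$ to
\[
 \eps^{-1}\int_0^R\mathbf 1_{\{1-\eps<|x|<1\}}\Big(\dot x\cdot\frac{x}{|x|}\Big)_-dt .
\]
At each time, the density of $(x,\dot x)$ is at most $c_NL^{-d}e^{-\Phi}M$. By Fatou's lemma, the expected number of such periods, summed over all pairs, is at most $\frac12c_NN\nu R$. Every good pair has a contact period, because $1-r\geq1/\kappa>\delta$. By (i), the expected number of remaining periods is at most $CN\rho R^{1-\beta_1}$.

Let $\mathsf t_s$ be the time that a collision orbit spends in $\{|x|<s\}$. By \eqref{eq:liou},
\[
 \int\mathsf t_s\,d\fm=m_s:=\int_{|x|<s}e^{-\Phi}\,dx,\qquad s\leq1 .
\]
The expected total contact time is at most $\frac12c_NN\rho Rm_1$. A good pair is in contact for a time at least $\mathsf t_{1-\delta}$, and $m_{1-\delta}\geq m_1-C\delta$. The set $\{|x|<1,\ |x\wedge\dot x|\leq\eps\}$ has $M\,dx\,d\dot x$-measure at most $C\eps$, while $\mathsf t_1\leq\pi/\Lambda$. Taking $\eps=R^{-\beta_1}$, we obtain
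\[
 \int_{\{\kappa>R^{1/10}\}}\mathsf t_1\,d\fm\leq C\eps+C\eps^{-1}R^{-\beta/10}\leq CR^{-\beta_1}.
\]
By \eqref{eq:mean}, good pairs account for all but $CN\rho R^{1-\beta_1}$ of the expected contact time.

\emph{Proof of {\rm(iv)}.} Consider the isolated pair under (G1) and (G2), and discard two events. The first is that $|W_i-W_j|$ exceeds $1/\rho$ before time $R+t$; its probability is at most $Ce^{-c/\rho}$. The second is that $x^\circ$ comes within distance $2$ of $L\mathbb Z^d\setminus\{0\}$ during $[R,R+t]$. Admissibility and $\fm$ are invariant under rotations, so $e^+$ is uniformly distributed given $(|v|,|b|,t_0)$. The conditional probability of the second event is therefore at most
\[
 C\sum_{0<|k|L\leq2|v|t+3}(|k|L)^{1-d}\leq C(1+|v|)\,tL^{-d}\leq C\rho(1+|v|)\,t .
\]
Outside these events, the pair moves freely after time $R$, apart from friction and noise. By Lemma~\ref{lem:stab} and $\gamma\leq\rho^7$, its relative position and velocity stay within $C\rho$ of $(x^\circ,\dot x^\circ)$ until time $R+t$. It has no further contact with itself, and \eqref{eq:varpi} gives $\varpi_{R+t}\leq C\rho(1+|v|)t$. Apply \eqref{eq:iso} at times $R$ and $R+t$, and integrate against $dt_0\,d\fm$.
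\end{proof}

\section{Volume growth}\label{sec:vol}

The upper bound in Theorem~\ref{thm:main} follows from a suitable choice of norm. For the lower bound, we estimate the determinant of the good collisions on one window and then restore the other interactions.

In both arguments, a couple $(i,I)$ is \emph{marked} if particle $i$ has a contact during the unit interval $I$ and belongs to no good pair in the slab containing $I$. By (G3), the particles that $i$ meets during $I$ are also marked. Each slab has at most twice as many marked couples as its value of $\cB$.

\subsection{The upper bound}

\begin{proposition}\label{prop:up}
We have $\widehat h(0)\leq\frac{d-1}{2}N\nu\log(1/\rho)+CN\rho$.
\end{proposition}
\begin{proof}
Use the norm $(|\psi|^2+\rho^{-2}|\dot\psi|^2)^{1/2}$. For a linear map $J$ with singular values $s_k$, put $\fs(J):=\sum_k\log^+s_k=\max_k\log\|\wedge^kJ\|$. This quantity is subadditive under composition and additive over orthogonal sums. For the flow of a linear equation, it is at most the time integral of the trace norm of the generator. By subadditivity, $\widehat h(0)\leq\E\,\fs(J_R(0))/R$.

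The matrix $J_R(0)$ splits into the blocks of the good pairs and one block for all other particles. In our norm, a particle without contacts has a generator of trace norm at most $2d\rho$. For a particle outside $\cG$, replace the weight $\rho^{-2}$ by $1$ on its marked intervals. The generators on these intervals contribute at most $C\cB$ in total, and each return to the original weight contributes $d\log(1/\rho)$. Thus the last block contributes at most $CN\rho R+C\cB\log(1/\rho)$.

For a collision block, $J^\circ$ is the product of $\mathsf M$ and two free flights. In our norm, $\mathsf M$ is the sum of a matrix of rank $d-1$ and norm at most $\kappa/\rho$, and a matrix of norm at most $2\kappa$. By Lemma~\ref{lem:stab}, passing from $J^\circ$ to $J^*$ changes each singular value by at most $\delta/\rho$. A good pair therefore contributes at most $(d-1)\log(1/\rho)+C\log\kappa$. Now apply Proposition~\ref{prop:count} and $R^{-\beta_1}\log(1/\rho)\leq C$.
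\end{proof}

\subsection{The determinant on a window}

Let $D_\tau^*$ be the determinant associated with $V^*$ on $[0,\tau]$.

\begin{proposition}\label{prop:win}
We have $\tau^{-1}\E\log|D^*_\tau(0)|\geq\frac{d-1}{2}N\nu\log(1/\rho)-CN\rho$.
\end{proposition}
\begin{proof}
\emph{Reduction to the boundary forms.} Let $B_k$ and $S_k$ refer to the whole system on the $k$th slab. For either choice of superscript, put
\[
 \cS:=\sum_{k=1}^KS_k[\psi_{k-1},\psi_k],\qquad \psi_0=\psi_K=0 .
\]
This is a block tridiagonal quadratic form on $\R^{n(K-1)}$. If it is positive definite, then
\begin{equation}\label{eq:hill}
 \det Q(\tau)=\det\cS\,\prod_{k=1}^K\det B_k .
\end{equation}
To see this classical identity, note that $Q_k:=Q(kR)$ satisfies the three-term recurrence defined by $\cS$, with $Q_0=0$ and $Q_1=B_1$. The pivots in block Gaussian elimination are therefore $B_{k+1}^{-1}Q_{k+1}Q_k^{-1}$, $1\leq k<K$.

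Let $\mathcal C$ be the set of good collisions in the window, each being a good pair together with its slab $k_c$. Let $X_c$ be the relative coordinate of this pair in $\psi_{k_c-1}$. Let $O_k$ act as $O$ on the collision blocks of slab $k$ and as the identity on its free blocks, and put $\xi_k:=\psi_k-O_k\psi_{k-1}$. Lemma~\ref{lem:block} gives
\begin{equation}\label{eq:lowS}
 R\,\cS^\circ\geq\sum_{k<K}\big(|\xi_k^{\rm free}|^2+c_0|\xi_k^{\rm coll}|^2\big)+c_0\sum_{c\in\mathcal C}|P_c^-X_c|^2 .
\end{equation}
Since $\|O_k\|\leq1$, we have $\sum_k|\psi_k|^2\leq K^2\sum_{k<K}|\xi_k|^2$. Hence $\cS^\circ\geq c_0/(RK^2)$, and Lemma~\ref{lem:stab} implies
\[
 \cS^*\geq(1-C\delta RK^2)\,\cS^\circ>0 .
\]
By \eqref{eq:par}, $\delta K^2\leq\rho$. Using \eqref{eq:hill} and Lemmas~\ref{lem:block} and~\ref{lem:stab}, we conclude that
\begin{equation}\label{eq:red}
 \log|D_\tau^*(0)|\geq\log\det\cS^\circ+nK\log R+\sum_{c\in\mathcal C}\Big((d-1)\log\frac{t_{*,c}}{\kappa_c}-C\Big)-CN\rho\tau .
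\end{equation}

\emph{A Gaussian integral.} Write $(\det\cS^\circ)^{-1/2}$ as the normalized integral of $e^{-\cS^\circ/2}$. The change of variables from $(\psi_k)_{k<K}$ to $(\xi_k)_{k<K}$ has Jacobian one, so \eqref{eq:lowS} gives
\[
 (\det\cS^\circ)^{-1/2}\leq R^{n(K-1)/2}\,c_0^{-d|\mathcal C|/2}\ \mathbf E\prod_{c\in\mathcal C}\exp\Big(-\frac{c_0}{2R}|P_c^-X_c|^2\Big).
\]
Under $\mathbf E$, the components of the $\xi_k$ are independent centered Gaussians, with variance $R$ on free blocks and $R/c_0$ on collision blocks.

Let $\ell_c\geq0$ be the number of consecutive slabs of the window, immediately before slab $k_c$, in which neither particle of $c$ belongs to a good pair. The increments $\xi$ of these two particles over these slabs add to $X_c$ a Gaussian vector with covariance $\ell_cRI$. They do not affect $X_{c'}$ for any other $c'$ with $k_{c'}\leq k_c$. Integrating over them bounds the factor indexed by $c$ by $(1+c_0\ell_c)^{-(d-1)/2}$, whatever the other variables are. We perform these integrations in decreasing order of $k_c$ and insert the result into \eqref{eq:red}. This yields
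\begin{equation}\label{eq:det}
 \log|D_\tau^*(0)|\geq\sum_{c\in\mathcal C}\Big((d-1)\log\frac{(1+\ell_c)\,t_{*,c}}{\kappa_c}-C\Big)-CN\rho\tau .
\end{equation}

\emph{Short flights.} Let $R\leq t\leq1/\rho$, and suppose that $(1+\ell_c)R\leq t$. One possibility is that $k_c\leq t/R$. Otherwise $c$ shares a particle with a good collision in slab $k_c-\ell_c-1$, which is then of the kind counted in Proposition~\ref{prop:count}(iv). Each such collision arises from at most two choices of $c$. Since $\rho\tau\geq1$,
\[
 \E\#\{c:(1+\ell_c)R\leq t\}\leq CN\rho t+CN\rho\tau\cdot\rho t\leq CN\rho\tau\cdot\rho t .
\]
Integration against $dt/t$ over $[R,1/\rho]$ gives
\[
 \E\sum_{c\in\mathcal C}\log^+\frac{1}{\rho R(1+\ell_c)}\leq CN\rho\tau .
\]
Finally, the logarithm in \eqref{eq:det} equals
\[
 \log\frac1\rho-\log\frac{1}{\rho R(1+\ell_c)}-\log\frac{R}{t_{*,c}}-\log\kappa_c .
\]
The claim follows from Proposition~\ref{prop:count}(i) and (ii).
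\end{proof}

\subsection{Restoring the other interactions}

Let $T=l\tau$ with $l\in\mathbb N$, and let $\cB_T$ be the sum of the values of $\cB$ over the slabs in $[0,T]$. Let $H^*$ be the direct sum over the $l$ windows of the Dirichlet operators $-\partial_t^2+V^*$. Write $\sn^*$ for its counting function and $\mathcal D^*$ for the product of the $l$ determinants.

\begin{lemma}\label{lem:comp}
For $0<\eta\leq1/4$,
\[
 \log|D_T(\ii\eta)|\geq\log|\mathcal D^*(0)|-C(\cB_T+nl)\log\frac1\eta-C\int_0^T(\|V\|_1+\|V^*\|_1)\,dt-C_N,
\]
where $C_N$ is deterministic and independent of $T$.
\end{lemma}
\begin{proof}
Impose $\psi=0$ at the endpoints of the windows, and $\psi_i=0$ at the endpoints of $I$ for every marked $(i,I)$. These are at most $nl+4d\cB_T$ conditions. Under them, the forms of $H_T$ and $H^*$ both split into a part supported on the marked couples and a part supported on the others. The second parts coincide. By \eqref{eq:form}, applied on each unit interval, each first part has at most $C\cB_T\sqrt{1+E_+}$ eigenvalues below $E$. Hence
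\[
 |\sn_T(E)-\sn^*(E)|\leq C(\cB_T+nl)\sqrt{1+E_+} .
\]
Put $g(E):=\frac12\log\frac{E^2+1}{E^2+\eta^2}$, so that $\int|g'(E)|\sqrt{1+E_+}\,dE\leq C\log(1/\eta)$. By \eqref{eq:had} and integration by parts,
\[
 \Big|\log\frac{|D_T(\ii)|}{|D_T(\ii\eta)|}-\log\frac{|\mathcal D^*(\ii)|}{|\mathcal D^*(\ii\eta)|}\Big|=\Big|\int g'\,(\sn_T-\sn^*)\,dE\Big|\leq C(\cB_T+nl)\log\frac1\eta .
\]
Apply the lower bound in Lemma~\ref{lem:i} to $D_T(\ii)$ and the upper bound to each factor of $\mathcal D^*(\ii)$. The terms $nT/\sqrt2$ cancel. It remains to use $|\mathcal D^*(\ii\eta)|\geq|\mathcal D^*(0)|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Set $a:=\beta_1/(20d)$. The lower bound on $\gamma$ then gives $\log(1/\eta_*)\leq CR^{\beta_1}$, with $\eta_*$ as in Proposition~\ref{prop:reg}. Take $\eta=\eta_*$ in Lemma~\ref{lem:comp}, take expectations, divide by $T$, and let $l\to\infty$. The estimate \eqref{eq:V1} also holds for $V^*$. By stationarity and Propositions~\ref{prop:reg} and~\ref{prop:count}(iii),
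\[
 \widehat h(0)\geq\frac1\tau\E\log|D_\tau^*(0)|-CR^{\beta_1}\Big(N\rho R^{-\beta_1}+\frac N\tau\Big)-CN(\rho+\gamma).
\]
Since $\tau\geq R/\rho$, the error terms total at most $CN\rho$. Propositions~\ref{prop:up} and~\ref{prop:win} now give
\[
 \Big|\widehat h(0)-\frac{d-1}{2}N\nu\log\frac1\rho\Big|\leq CN\rho ,
\]
and \eqref{eq:hhat} transfers this estimate to $h$. At most $n$ of the $\lambda_k$ are positive, so $\lambda_1\geq h/n$.
\end{proof}

\appendix
\section{Some scattering estimates}\label{app}

We use the following consequence of Cartan's minimum modulus theorem \cite[Lecture~11]{Le}. Let $I$ be a compact interval in a domain $\Omega\subset\mathbb C$, and let $C_0\geq1$. There are $C,c>0$, depending on these data, such that every holomorphic $G$ on $\Omega$ with $|G|\leq C_0$ and $\max_I|G|\geq1$ satisfies
\begin{equation}\label{eq:cartan}
 \big|\{\xi\in I:|G(\xi)|\leq s\}\big|\leq Cs^c,\qquad s>0 .
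\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:tail}]
Put $\Psi:=2\phi$ and $\sigma(s):=-s\Psi'(s)\geq0$. Up to rotations and time shifts, a collision orbit is determined by its minimal distance $r$ and its speed $u$ at that distance. We have $\Lambda=ru$ and $\mathcal E:=|v|^2/2=u^2/2+\Psi(r)$. In these variables,
\[
 d\fm=C\Lambda^{d-2}e^{-\mathcal E/2}\,d\mathcal E\,d\Lambda=C\Lambda^{d-2}e^{-\mathcal E/2}\big(u^2+\sigma(r)\big)\,dr\,du\leq Ce^{-u^2/8}\,dr\,du .
\]
For small $\eps$, we may therefore restrict to $\eps\leq r\leq1-\eps$ and $\eps\leq u\leq1/\eps$, at a cost of $O(\eps)$ in measure. It suffices to prove that $\kappa\leq\eps^{-C}$ outside a further set of measure $O(\eps)$. Only the matrix norms in the definition of $\kappa$ require an argument.

\emph{The transfer matrices.} Choose coordinates in which the orbit lies in the $(x_1,x_2)$-plane, and put $x^\perp:=(-x_2,x_1,0,\dots,0)$. The $d$ functions $\dot x$, $x^\perp$ and $x_1e_k$, $3\leq k\leq d$, solve the linearized equation, and their mutual Wronskians vanish. Let $\mathsf X$ be the $2d\times d$ matrix whose columns are the corresponding vectors $(\psi,\dot\psi)$. While the orbit is in the ball, $\|\mathsf X\|\leq\eps^{-C}$.

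The last $d-2$ columns are orthogonal to each other and to the first two. Every column but the first has length at least $\eps^C$, because $|x_1\dot x_2-x_2\dot x_1|=\Lambda$. The vector $(\dot x,x)$ is orthogonal to the second column, and its product with the first is $|\dot x|^2+x\cdot\ddot x\geq\Lambda^2$. Hence the least singular value of $\mathsf X$ is at least $\eps^C$.

Write a general solution as $(\psi,\dot\psi)=\mathsf Xa_1+\mathsf J\mathsf Xa_2$, where $\mathsf J$ is the standard symplectic matrix. Constancy of the Wronskians means that $\mathsf X^\top\mathsf Xa_2$ is constant. Since $\mathsf X$ solves the equation, we also have $|\dot a_1|\leq\eps^{-C}|a_2|$. The time spent in the ball is at most $\pi\eps^{-2}$. The transfer matrices inside the ball, and therefore $\mathsf M$, have norm at most $\eps^{-C}$.

\emph{The deflection angle.} Let $\theta$ be the deflection angle, viewed as a function of $|b|$ and $|v|$. The matrix $\mathsf C^\perp$ is the derivative of the outgoing velocity with respect to $b$. Its singular values are $|v|\,|\partial_{|b|}\theta|$ and, with multiplicity $d-2$, $|v|\sin\theta/|b|$. The classical formula for $\theta$, after the substitution $s=r/\cos y$, reads
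\[
 \theta=\pi-2\int_0^{\pi/2}(1+\zeta g)^{-1/2}\,dy,\qquad \zeta:=\frac{2}{u^2},\qquad g:=\frac{\Psi(r)-\Psi(s)}{\sin^2y}.
\]
Since $\sin^2y=(s^2-r^2)/s^2$, Assumption~\ref{as} gives $g\leq C$ and
\begin{equation}\label{eq:g}
 g\asymp\min\{s^2,1\}\quad\text{if }r\leq r_1,\qquad g\geq c\,\eps^{m+1}\quad\text{if }r_1\leq r\leq1-\eps .
\end{equation}
Thus $\sin\theta\geq\eps^C$.

At fixed $|v|$, we have $\partial_r\zeta=\zeta^2\Psi'(r)$ and $0<\partial_r|b|=(u+\sigma(r)/u)/|v|\leq\eps^{-C}$. Differentiation under the integral gives $\partial_r\theta=-\zeta\mathcal F/r$, where
\[
 \mathcal F(r,\zeta):=\int_0^{\pi/2}(\xi-k)\,\frac{g\,dy}{(1+\zeta g)^{3/2}},\qquad \xi:=\zeta\sigma(r),\qquad k:=\frac{\sigma(s)-\sigma(r)}{\Psi(r)-\Psi(s)} .
\]
Let $\mathcal I(r,\zeta)$ be the same integral without the factor $\xi-k$. By \eqref{eq:g}, $\mathcal I\geq\eps^C$; also $\sigma(r)\geq\eps^C$. It remains to prove that $|\mathcal F|\geq\eps^C$ outside a set of measure $O(\eps)$.

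\emph{Regions with a fixed sign.} If $r\geq r_1$, then $k\leq0$ by Assumption~\ref{as}, so $\mathcal F\geq\xi\mathcal I$.

Now let $r\leq r_1$. Both $|\sigma(s)-\sigma(r)|\leq C\min\{s^2-r^2,1\}$ and $\Psi(r)-\Psi(s)\geq c\min\{s^2-r^2,1\}$ hold, so $|k|\leq C_1-1$ for some constant $C_1$. Hence $\mathcal F\geq\mathcal I$ when $\xi\geq C_1$.

Because $\phi''(0)<0$, there is $s_0\in(0,r_1)$ such that $\sigma'(s)\geq cs$ on $(0,s_0]$. For $r\leq s_0/4$, we then have $k\geq c$ where $s\leq s_0$, and $k\geq-Cr^2$ where $s\geq s_0$. The sets $\{y:s\geq s_0\}$ and $\{y:s_0/2\leq s\leq s_0\}$ both have length comparable to $r$, and $g\asymp1$ on both. The part $s\leq s_0$ therefore carries a fixed fraction of $\mathcal I$. Consequently, there are $r_0,c_1>0$ such that $\mathcal F\leq-c_1\mathcal I$ when $r\leq r_0$ and $\xi\leq c_1$.

\emph{The remaining region.} Fix $r\leq r_1$, and put
\[
 G_r(\xi):=\frac{\mathcal F(r,\xi/\sigma(r))}{\mathcal I(r,C_1/\sigma(r))},\qquad\text{so that}\quad G_r(C_1)\geq1 .
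\]
On a small fixed complex neighborhood of $[c_1,C_1]$,
\[
 |1+\xi g/\sigma(r)|\geq c\big(1+C_1g/\sigma(r)\big).
\]
Thus $G_r$ is holomorphic and bounded there, uniformly in $r$. For $r_0\leq r\leq r_1$, we have $g\asymp1$ and $\sigma(r)\asymp1$, so the same holds on a fixed neighborhood of $[0,C_1]$. In either case \eqref{eq:cartan} applies with constants independent of $r$.

In our range of parameters, $|du/d\xi|\leq\eps^{-C}$ and $\mathcal I(r,C_1/\sigma(r))\geq\eps^C$. Take $s$ in \eqref{eq:cartan} to be a sufficiently high power of $\eps$. For each $r$, we obtain $|\mathcal F|\geq\eps^C$ outside a set of values of $u$ of length at most $\eps$. Integration in $r$ completes the proof.
\end{proof}

\end{document}
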